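\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}

\title{On sets of unit Hausdorff density in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study subsets of a sub-Riemannian manifold whose Hausdorff measure has density one for the Carnot--Carath\'eodory distance. We prove that, in every manifold of step at most three, equiregular or not, these are exactly the rectifiable sets of integer dimension. The same holds in arbitrary step if the metric lines of the nilpotent approximations are normal geodesics of subgroups, as happens for Goursat structures. This settles the Hausdorff density conjecture for these spaces. The main point is that every blow-up of such a set is isometric to a Euclidean space, although it may be curved inside the nilpotent approximation.
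\end{abstract}

\section{Introduction}

Throughout, a sub-Riemannian manifold is a connected smooth $n$-manifold $M$, endowed with a bracket generating distribution $\Delta$ of constant rank $m$ and with a smooth scalar product on $\Delta$. The Carnot--Carath\'eodory distance $d$ between two points is the infimum of the lengths of the horizontal curves joining them. The \emph{step} at $q\in M$ is the least $s$ such that the brackets of length at most $s$ of horizontal vector fields span $T_qM$. We do not assume that the structure is equiregular.

Let $\alpha>0$, and let $\HH^\alpha$ be the Hausdorff measure of $d$, built with the gauge $(\diam A)^\alpha$. A measurable set $E$ with $\HH^\alpha(E)<\infty$ has \emph{unit density} if
\[
\lim_{r\to0}\frac{\HH^\alpha(E\cap B(q,r))}{(2r)^\alpha}=1\qquad\text{for $\HH^\alpha$-a.e. }q\in E,
\]
where $B(q,r)$ is the closed ball. It is \emph{$k$-rectifiable} if it is covered, up to an $\HH^k$-null set, by countably many Lipschitz images of subsets of $\R^k$. Kirchheim \cite{Ki} proved that, in any metric space, a $k$-rectifiable set of finite $\HH^k$ measure has unit density. We are concerned with the converse.

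\begin{description}
\item[Q1] If a set of positive measure in a sub-Riemannian manifold has unit density, must $\alpha$ be an integer and the set be rectifiable?
\end{description}

In Euclidean space the answer is a classical theorem, due to Besicovitch \cite{Be} for one-dimensional sets in the plane, to Marstrand \cite{Ma1,Ma2} for two-dimensional sets in $\R^3$ and for the integrality of $\alpha$, and to Mattila \cite{Mat} in general. Preiss and Ti\v ser \cite{PT} settled the case $\alpha=1$ in every metric space. The extension to higher dimensions in metric spaces is a longstanding conjecture, see \cite{JM}.

Julia and Merlo \cite{JM} proved this conjecture in homogeneous groups with a smooth-box norm. They enlarge the ball without increasing its diameter, and they point out that their construction does not work for the Carnot--Carath\'eodory distance, even in the Heisenberg group. When $\alpha$ is the dimension of a Carnot group, {\bf Q1} reduces to showing that balls are not isodiametric, a problem studied by Rigot \cite{Ri}.

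We answer {\bf Q1} in every dimension and rank, up to step three.

\begin{theorem}\label{t:three}
Let $M$ be a sub-Riemannian manifold of step at most three at every point. Let $\alpha>0$ and let $E\subset M$ be $\HH^\alpha$-measurable, with $0<\HH^\alpha(E)<\infty$. Then $E$ has unit density if and only if $\alpha$ is an integer and $E$ is $\alpha$-rectifiable.
\end{theorem}

This covers contact, Martinet, Engel and Cartan structures, and all Carnot groups of step two or three.

The proof takes place in the nilpotent approximation $Z_q$ of $M$ at a point $q$, which is a homogeneous space of a Carnot group $G_q$. A \emph{line} is an isometric embedding of $\R$. We call $q$, $G_q$ and $Z_q$ \emph{tame} if every line of $G_q$ through the identity is a normal geodesic of some Carnot subgroup (Definition \ref{d:tame}). The bound on the step is used only to get this property.

\begin{theorem}\label{t:tame}
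The conclusion of Theorem \ref{t:three} holds in a sub-Riemannian manifold of arbitrary step, provided that $\HH^\alpha$-a.e. point of $E$ is tame.
\end{theorem}

Groups with no strictly abnormal minimizers are tame. So are groups whose Lie algebra has an abelian ideal of codimension one, such as the nilpotent approximations of equiregular Goursat structures of any step.

Blowing up a set of unit density, one obtains a nonzero Radon measure $\mu$ on $Z_q$, with support $X$, such that
\begin{align}
\mu(B(x,r))&=(2r)^\alpha &&\text{for all }x\in X,\ r>0,\label{U}\\
\mu(A)&\le(\diam A)^\alpha &&\text{for all compact sets }A.\label{I}
\end{align}
This leads to a second question.

\begin{description}
\item[Q2] Which measures satisfy \eqref{U} and \eqref{I}?
\end{description}

In the setting of \cite{JM}, the projection to the first layer is almost isometric on pieces of a set of unit density, and one concludes by the Euclidean theorem. In step three, \eqref{U} and \eqref{I} do not force the projection to be isometric on $X$. Indeed, the length measure of any line satisfies both conditions, and the Engel group has lines whose projection is a looped elastica \cite{AS}. The right answer to {\bf Q2} is therefore an intrinsic one.

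\begin{theorem}\label{t:rigid}
Let $\alpha>0$ and let $\mu$ be a nonzero Radon measure on a tame nilpotent approximation, satisfying \eqref{U} and \eqref{I}. Then $\alpha$ is an integer $k\le m$, and the support of $\mu$ is isometric to Euclidean $\R^k$.
\end{theorem}

The proof starts from Marstrand's observation \cite{Ma1}, also used in \cite{Mat}, that \eqref{U} and \eqref{I} make $X$ symmetric about each of its points. Here the symmetries are not known to be isometries. We show that they preserve $\mu$ and are piecewise analytic, and we deduce that $X$ contains an open Riemannian manifold of dimension $\alpha$. Its geodesic symmetries preserve volume, and its small balls have Euclidean volume. A study of the Jacobian of the exponential map then gives flatness.

As a byproduct we get the following restriction on the dimension.

\begin{corollary}\label{c:dim}
Assume that every point of $M$ is tame. If $\alpha$ is not an integer, or if $\alpha>m$, then a measurable set of finite $\HH^\alpha$ measure has density one at almost none of its points.
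\end{corollary}

We do not settle {\bf Q1} without the tameness assumption. In high step, minimizers of finite length can be nonsmooth \cite{CJ} and can branch \cite{RSS}, and our argument does not apply if lines do so.

The paper is organized as follows. Section \ref{s:basic} collects the facts we need on measures and geodesics. In Section \ref{s:nilp} we pass to the nilpotent approximation. Theorem \ref{t:rigid} is proved in Sections \ref{s:integer} and \ref{s:flat}, and the remaining statements in Section \ref{s:end}.

\section{Basic definitions}\label{s:basic}

Analytic always means real analytic, and submanifolds are embedded. A \emph{segment} is an isometric embedding of a compact interval.

\subsection{Hausdorff measures}

We use two results valid in metric spaces. The first is \cite[2.10.17--2.10.19]{Fe}.

\begin{theorem}\label{t:federer}
Let $E$ be $\HH^\alpha$-measurable with $\HH^\alpha(E)<\infty$. For $\HH^\alpha$-a.e. $q\in E$,
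\[
\lim_{r\to0}\ \sup\left\{\frac{\HH^\alpha(E\cap A)}{(\diam A)^\alpha}\ :\ q\in A,\ 0<\diam A<r\right\}\le1 .
\]
For $\HH^\alpha$-a.e. $q\notin E$ one has $\HH^\alpha(E\cap B(q,r))=o(r^\alpha)$.
\end{theorem}

The second is a special case of a theorem of Bate \cite[Theorem 1.1]{Ba}.

\begin{theorem}\label{t:bate}
Let $E$ be an $\HH^k$-measurable subset of a complete metric space, with finite measure and positive lower density almost everywhere. Suppose that for $\HH^k$-a.e. $q\in E$ there are sets $E_r\subset E\cap B(q,r)$ such that, as $r\to0$,
\begin{itemize}
\item[(i)] $\HH^k(E\cap B(q,r)\setminus E_r)=o(r^k)$;
\item[(ii)] the Gromov--Hausdorff distance between $E_r$ and a ball of radius $r$ in $\R^k$ is $o(r)$.
\end{itemize}
Then $E$ is $k$-rectifiable.
\end{theorem}

\subsection{Geodesics in Carnot groups}

Let $G$ be a Carnot group, with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$ and a scalar product on $V_1$. The \emph{control} of a horizontal curve $c$ is $u=c^{-1}\dot c\in V_1$.

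\begin{definition}\label{d:tame}
The group $G$ is \emph{tame} if, for every line $c$ with $c(0)=e$, there are a subspace $W\subset V_1$ and a covector $\lambda\in\mathfrak g^*$ such that, for a.e. $t$,
\begin{equation}\label{normal}
u(t)\in W,\qquad \langle u(t),w\rangle=\lambda(\Ad_{c(t)}w)\quad\text{for all }w\in W.
\end{equation}
\end{definition}

This is the equation of normal geodesics in the subgroup $G_W$ generated by $W$. It is an ordinary differential equation for $c$, analytic in $(c,W,\lambda)$. Its solutions have constant speed, since $\frac{d}{dt}|u|^2=2\lambda(\Ad_c[u,u])=0$. Hence they are defined on $\R$, and the solution with $c(0)=e$ is analytic in $(t,W,\lambda)$.

The first case of the next statement is due to Tan and Yang \cite{TY}. We recall the argument in the form given in \cite[Section 6]{LM}.

\begin{proposition}\label{p:tame}
If $s\le3$, or if $\mathfrak g$ has an abelian ideal of codimension one, then $G$ is tame.
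\end{proposition}

\begin{proof}
Let $c$ be a segment starting at $e$. Put $\xi(t)=\int_0^tu$ and let $W$ be the span of the vectors $\xi(t)$. Then $c$ is a minimizer of $G_W$. Suppose that it is not normal in $G_W$. By the Goh condition \cite[Chapter 20]{AgS}, there is a nonzero covector $\lambda$ on the Lie algebra $\mathfrak g_W$ of $G_W$ with
\[
\lambda\bigl(\Ad_{c(t)}(W\oplus[W,W])\bigr)=0\qquad\text{for all }t.
\]
In particular $\lambda$ vanishes on $W\oplus[W,W]$. If $s\le3$, the condition gives $\lambda([\xi(t),[W,W]])=0$ for all $t$. Thus $\lambda=0$, a contradiction.

Now let $\mathfrak a$ be an abelian ideal of codimension one. If $W\subset\mathfrak a$, then $\mathfrak g_W=W$ and $\lambda=0$. Otherwise write $W=\R A\oplus(W\cap\mathfrak a)$. The $A$-component $a(t)$ of $\xi(t)$ is not constant, and $\Ad_{c(t)}w=e^{a(t)\ad A}w$ for $w\in W\cap\mathfrak a$. So $\lambda$ vanishes on every $(\ad A)^iw$. These vectors and $A$ span $\mathfrak g_W$, and again $\lambda=0$.

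Left translations preserve \eqref{normal}, up to a change of $\lambda$. Hence a line satisfies an equation \eqref{normal} on each bounded interval. It is therefore analytic, and the equation valid on $[-1,1]$ holds on $\R$.
\end{proof}

\subsection{Volume-preserving symmetries}

Let $(N,g)$ be an analytic Riemannian $k$-manifold, possibly incomplete. For a unit vector $v\in T_xN$, let $v_s$ be its image under the geodesic flow, and let $\theta(v,t)$ be the Jacobian of $\exp_x$ at $tv$, for $t$ small. The next two facts are classical, see \cite{KPV} and \cite{GV}. Manifolds as in (i) are known as D'Atri spaces.

\begin{lemma}\label{l:riem}
(i) If all local geodesic symmetries preserve volume, then the germ of $\theta(v_s,\cdot)$ at $0$ and the number $\Ric(v_s,v_s)$ do not depend on $s$.

(ii) If $\Ric\le0$ and all small balls have Euclidean volume, then $N$ is flat.
\end{lemma}

\begin{proof}
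Write $\theta(v,t)=\sum_ja_j(v)t^j$, where $a_0=1$, $a_1=0$ and $a_2=-\Ric(v,v)/6$.

(i) The assumption reads $\theta(v,t)=\theta(-v,t)$. On any manifold $\theta(v,t)=\theta(-v_t,t)$, see \cite[Lemma 6.12]{Bs}. Hence $\sum_j(a_j(v_t)-a_j(v))t^j=0$. If $a_0,\dots,a_{j-1}$ are invariant under the flow, the coefficient of $t^{j+1}$ shows that $a_j$ is invariant too.

(ii) We may assume $k\ge2$. The mean of $\theta(\cdot,t)$ on each unit sphere is $1$, so the scalar curvature vanishes and $\Ric=0$. Bishop's inequality gives $\theta\le1$, hence $\theta=1$. The equality case of that inequality gives flatness.
\end{proof}

\section{The nilpotent approximation}\label{s:nilp}

\subsection{Privileged coordinates and lines}

We recall the following facts from \cite{Bel}. Fix $q\in M$ and privileged coordinates centred at $q$, with dilations $\delta_r$. The nilpotent approximation is $Z=Z_q=\R^n$, with an orthonormal frame of complete, bracket generating, polynomial vector fields $Y_1,\dots,Y_m$. From now on $d$ denotes the distance of $Z$, and $d_M$ that of $M$.
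\begin{itemize}
\item The space $(Z,d)$ is proper and geodesic. As $r\to0$, the distances $r^{-1}d_M(\delta_rx,\delta_ry)$ converge to $d(x,y)$ uniformly on compact sets, and their balls of given centre and radius stay in a compact set.
\item The projection $\pi:Z\to\R^m$ onto the coordinates of weight one can be normalized so that $d\pi(Y_i)=e_i$. In particular it is $1$-Lipschitz.
\item The $Y_i$ generate the Lie algebra of a Carnot group $G=G_q$, with $V_1=\R^m$, whose step is at most the step of $M$ at $q$. This group acts analytically on $Z$ on the right.
\end{itemize}

A horizontal curve $\gamma$ of $Z$ can be written $\gamma(t)=\gamma(0)\cdot c(t)$, where $c(0)=e$ and $c$ has control $u=(\pi\circ\gamma)'$. If $\gamma$ is a line then so is $c$, because the orbit maps are $1$-Lipschitz.

Let $\mathcal N$ be the set of triples $\nu=(x,W,\lambda)$, where $x\in Z$, $W$ is a nonzero subspace of $V_1$, and $\lambda\in\mathfrak g^*$ has a restriction to $W$ of norm one. It is a finite disjoint union of analytic manifolds. Put
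\[
\Gamma(\nu,t)=x\cdot c(t),
\]
where $c$ solves \eqref{normal} with $c(0)=e$. The map $\Gamma:\mathcal N\times\R\to Z$ is analytic, and each $\Gamma(\nu,\cdot)$ is horizontal with unit speed. If $q$ is tame, \emph{every line of $Z$ is one of the curves $\Gamma(\nu,\cdot)$}. In particular, two lines that agree on an interval are equal.

\subsection{Blow-ups}

\begin{proposition}\label{p:blow}
Let $E\subset M$ have unit density. Then $\HH^\alpha$-a.e. $q\in E$ lies in a compact set $K\subset E$ with the following properties.
\begin{itemize}
\item[(i)] $\HH^\alpha(E\cap B(q,r)\setminus K)=o(r^\alpha)$.
\item[(ii)] Every sequence $r_j\to0$ has a subsequence along which the sets $K_j=\delta_{1/r_j}K$ converge, in the sense of Kuratowski, to the support $X\ni0$ of a Radon measure on $Z_q$ satisfying \eqref{U} and \eqref{I}.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{t:federer} and Egorov's theorem, almost all of $E$ is covered by countably many compact sets $K\subset E$ with the following property. There is a function $\eps(r)\to0$ such that, for small $r$,
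\begin{align}
\HH^\alpha(E\cap B(p,r))&\ge(1-\eps(r))(2r)^\alpha&&\text{if }p\in K,\label{low}\\
\HH^\alpha(A)&\le(1+\eps(r))\,r^\alpha&&\text{if }A\subset K,\ \diam A\le r.\label{up}
\end{align}
Property (i) holds at a.e. $q\in K$, by Theorem \ref{t:federer} applied to $E\setminus K$.

Fix such a $q$. Let $\mu_j$ be the image of $r_j^{-\alpha}\HH^\alpha|_E$ under $\delta_{1/r_j}$. By (i) and \eqref{up}, a subsequence converges weakly to a Radon measure $\mu$, and $\mu_j|_{K_j}$ has the same limit. Hence every point of the support $X$ of $\mu$ is a limit of points of $K_j$.

If $A'$ is a bounded open set, \eqref{up} gives $\mu(A')\le\liminf\mu_j(A'\cap K_j)\le(\diam A')^\alpha$. This proves \eqref{I}. Let $x$ be a limit of points $x_j\in K_j$ along some subsequence, and let $r'<r$. The ball of centre $x_j$ and radius $r'$ for the rescaled distance is eventually contained in $B(x,r)$. So \eqref{low} gives $\mu(B(x,r))\ge(2r')^\alpha$. Thus $x\in X$, and \eqref{U} follows from this bound and \eqref{I}. The argument applies to $x=0$.
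\end{proof}

\section{Proof of Theorem \ref{t:rigid}: the dimension is an integer}\label{s:integer}

In this section and the next, $Z$ is tame and $\mu$, $X$ are as in Theorem \ref{t:rigid}. By \eqref{U}, points and spheres centred on $X$ are $\mu$-null. Moreover
\begin{equation}\label{muH}
\mu=\HH^\alpha|_X .
\end{equation}
Indeed, \eqref{I} gives $\mu\le\HH^\alpha|_X$. By \eqref{U} and the $5r$-covering lemma, $\mu$-null subsets of $X$ are $\HH^\alpha$-null. The opposite inequality then follows from \eqref{U} and Vitali's covering theorem for the doubling measure $\mu$.

\subsection{Reflections}

\begin{lemma}\label{l:line}
Let $x,y\in X$ and $r=d(x,y)>0$. There is exactly one segment from $x$ to $y$, and it extends to a unique line $\gamma_{xy}$ with $\gamma_{xy}(0)=x$. The point $z=\gamma_{xy}(2r)$ belongs to $X$, and it is the only point of $X$ such that
\begin{equation}\label{anti}
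d(y,z)=r,\qquad d(x,z)=2r.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that no $z\in X$ satisfies \eqref{anti}. By compactness there is $0<\eta<r/2$ such that $d(x,z)\le2r-3\eta$ on $X\cap B(y,r)$. The set $X\cap(B(y,r-\eta)\cup B(x,\eta/2))$ then has diameter at most $2r-2\eta$ and measure $(2r-2\eta)^\alpha+\eta^\alpha$. This contradicts \eqref{I}.

So any segment with endpoints in $X$ can be prolonged, on either side, to a segment twice as long with endpoints in $X$. Alternating the two sides, we extend it to a line. If two segments join $x$ to $y$, we may use the same prolongations for both. The two lines then agree on an interval, so the segments are equal.

Finally, let $z\in X$ satisfy \eqref{anti}. The segment from $x$ to $z$ passes through $y$. Hence $\gamma_{xz}=\gamma_{xy}$ and $z=\gamma_{xy}(2r)$.
\end{proof}

We write $z=\sigma_y(x)$, set $\sigma_y(y)=y$, and define
\[
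T:X\times X\to X\times X,\qquad T(x,y)=(y,\sigma_y(x)).
\]
Since \eqref{anti} is a closed condition, $\sigma_y(x)$ is continuous in $(x,y)$. Each $\sigma_y$ is an involution, so $T$ is a homeomorphism. For fixed $x$ the map $y\mapsto\sigma_y(x)$ is injective, because $y$ is the midpoint of the segment from $x$ to $\sigma_y(x)$. By uniqueness of lines,
\begin{equation}\label{orbit}
T^i(x,y)=\bigl(\gamma_{xy}(ir),\gamma_{xy}((i+1)r)\bigr),\qquad i\in\mathbb Z,\quad r=d(x,y)>0.
\end{equation}
Consequently, if $x_j$ is bounded and $0<d(x_j,y_j)\to0$, a subsequence of the lines $\gamma_{x_jy_j}$ converges locally uniformly to \emph{a line contained in $X$}.

\begin{lemma}\label{l:pres}
Each $\sigma_y$ preserves $\mu$. Hence $T$ preserves $\mu\otimes\mu$.
\end{lemma}

\begin{proof}
Put $\rho=d(y,\cdot)$. Let $f$ be continuous on $X$, with support in $\{a<\rho<b\}$ for some $0<a<b$, and put $\varphi=f-f\circ\sigma_y$. Fix $\eps>0$ and consider the sets
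\[
A_{t,r}=\{x\in X:\ \rho(x)\le r+t(\varphi(x)-\eps)\}.
\]
We claim that $\diam A_{t,r}\le2r$ for all $r\in[a,b]$, if $t>0$ is small. Otherwise there are $t_j\downarrow0$, $r_j\in[a,b]$ and $x_j,x_j'\in A_{t_j,r_j}$ with $d(x_j,x_j')>2r_j$. Then $\rho(x_j)+\rho(x_j')>2r_j$, so $\varphi(x_j)+\varphi(x_j')>2\eps$. Along a subsequence we get limits $x,x'\in B(y,r)$ with $d(x,x')\ge2r$. By Lemma \ref{l:line}, $x'=\sigma_y(x)$. Thus $\varphi(x)+\varphi(x')=0$, a contradiction.

By \eqref{U} and \eqref{I}, the claim gives $\mu(A_{t,r})\le\mu(A_{0,r})$. Let $h(s)$ be the length of $[a,b]\cap[s,\infty)$. Integrating in $r\in[a,b]$, we obtain
\[
\int\bigl[h(\rho-t(\varphi-\eps))-h(\rho)\bigr]\,d\mu\le0 .
\]
Divide by $t$ and let $t\to0$. Since spheres are null, dominated convergence gives $\int_{\{a<\rho<b\}}(\varphi-\eps)\,d\mu\le0$. Letting $\eps\to0$, and then replacing $f$ with $-f$, we find $\int f\,d\mu=\int f\circ\sigma_y\,d\mu$. The statement on $T$ follows from Fubini's theorem.
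\end{proof}

\subsection{Analyticity of the reflections}

Let $X^{(2)}$ be the set of pairs of distinct points of $X$. We say that $\sigma$ is \emph{analytic on} a set $C\subset X^{(2)}$ if $\sigma_y(x)=F(x,y)$ on $C$, for some analytic map $F$ defined on a neighbourhood of $C$ in $Z\times Z$.

\begin{lemma}\label{l:analytic}
The set $X^{(2)}$ is a countable union of compact sets on which $\sigma$ is analytic. Hence every nonempty locally compact subset of $X^{(2)}$ has a nonempty relatively open subset on which $\sigma$ is analytic.
\end{lemma}

\begin{proof}
On $\mathcal N\times(0,\infty)$ consider the analytic map $\Psi(\nu,r)=(\Gamma(\nu,0),\Gamma(\nu,r))$. We always have $r\ge d(\Psi(\nu,r))$, and we call $(\nu,r)$ \emph{minimizing} when equality holds. Every point of $X^{(2)}$ is the image of a minimizing point, by Lemma \ref{l:line} and tameness.

Cover $\mathcal N\times(0,\infty)$ by countably many connected analytic submanifolds $S$ such that $\Psi|_S$ and $(\Psi,r)|_S$ have constant rank. This is possible by induction on the dimension. Indeed, on a connected manifold the points where one of the ranks is not maximal lie locally in the zero set of a nonzero analytic function $\psi$. That set is covered by the hypersurfaces $\{\partial^\beta\psi=0,\ d\partial^\beta\psi\neq0\}$, where $\beta$ runs over the multi-indices.

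Suppose that $S$ contains a minimizing point. At that point $r$ has a minimum on the fibre of $\Psi|_S$, so the two ranks agree. They therefore agree on all of $S$, and $r$ is locally constant on the fibres. By the rank theorem, $S$ is covered by countably many open sets $U$ with the following property. There is an analytic map $\zeta$, from a neighbourhood of $\Psi(U)$ in $Z\times Z$ to $U$, such that $(\Psi,r)$ takes the same value at $a$ and at $\zeta(\Psi(a))$ for every $a\in U$. Define
\[
F(x,y)=\Gamma(\nu,2r),\qquad\text{where }(\nu,r)=\zeta(x,y).
\]

Let $a\in U$ be minimizing, with $\Psi(a)=(x,y)\in X\times X$. Then $(\nu,r)=\zeta(x,y)$ is minimizing too, so $\Gamma(\nu,\cdot)|_{[0,r]}$ is the segment from $x$ to $y$. By analyticity $\Gamma(\nu,\cdot)=\gamma_{xy}$, and $F(x,y)=\sigma_y(x)$. The points $a$ just considered form a closed, hence $\sigma$-compact, subset of $U$. This proves the first assertion. The second follows from Baire's theorem.
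\end{proof}

\subsection{A submanifold of full dimension}

Let $k\ge0$ be the largest dimension of an analytic submanifold of $Z$ contained in $X$. An analytic map from a manifold to $Z$, with values in $X$, has rank at most $k$ everywhere.

That a set with many smooth symmetries should be a manifold is a familiar principle, see \cite{RSS2}. Here no transitive family of smooth symmetries is available at first, and the invariance of the measure takes its place.

\begin{proposition}\label{p:dim}
One has $\alpha=k$.
\end{proposition}

\begin{proof}
Let $L\subset X$ be an analytic submanifold of dimension $k$. The Euclidean distance is locally bounded by a multiple of $d$, so $\HH^k(L)>0$. By \eqref{muH}, $k\le\alpha$. We prove the opposite inequality in three steps.

\smallskip
$(i)$ \emph{Near some point, the lines contained in $X$ use at most $k$ directions.}
Apply Lemma \ref{l:analytic} to $(X\times L)\cap X^{(2)}$. Then apply it to the image of the resulting open set under the homeomorphism $(x,y)\mapsto(\sigma_y(x),y)$. We obtain nonempty open sets $U\subset X$ and $L'\subset L$, and analytic maps $F$ and $\widetilde F$, such that
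\[
F(x,y)=\sigma_y(x),\qquad \widetilde F(F(x,y),y)=x\qquad\text{on }U\times L'.
\]
For $x\in U$ the map $F(x,\cdot)|_{L'}$ is injective, so it has rank $k$ somewhere. After shrinking $U$, there is $y_0\in L'$ at which it has rank $k$ for every $x\in U$. Consider the linear maps
\[
\Lambda(x)=d\pi\circ\partial_1\widetilde F(F(x,y_0),y_0)\circ\partial_2F(x,y_0):T_{y_0}L\to\R^m,\qquad x\in U.
\]

Let $\gamma$ be a line contained in $X$, with $\gamma(t)\in U$. Near $(t,y_0)$, the map $(t,y)\mapsto F(\gamma(t),y)$ on $\R\times L'$ is analytic and has values in $X$. Its rank is at most $k$, so $\partial_1F\,\dot\gamma(t)\in\partial_2F(T_{y_0}L)$. Differentiating $\widetilde F(F(\gamma(t),y_0),y_0)=\gamma(t)$, we find
\[
(\pi\circ\gamma)'(t)\in\im\Lambda(\gamma(t)).
\]

Choose $x_0\in U$ where the rank of $\Lambda$ is maximal. Then $\im\Lambda(x)\to\im\Lambda(x_0)$ as $x\to x_0$ in $X$. Let $f$ be the composition of $\pi$ with the orthogonal projection onto $\im\Lambda(x_0)$. It is a $1$-Lipschitz map into a Euclidean space of dimension at most $k$. Given $0<\eps<1/2$, there is $\tau>0$ such that every line $\gamma$ contained in $X$ satisfies
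\begin{equation}\label{speed}
|(f\circ\gamma)'(t)|\ge1-\eps\qquad\text{whenever }\gamma(t)\in B(x_0,3\tau).
\end{equation}

\smallskip
$(ii)$ \emph{The map $f$ almost preserves the distance of most close pairs.}
On $X^{(2)}$ put
\[
D(x,y)=1-\frac{|f(x)-f(y)|}{d(x,y)}\in[0,1],\qquad N(x,y)=\left\lfloor\frac{\tau}{d(x,y)}\right\rfloor .
\]
We claim that, for some $0<r<\tau$,
\begin{equation}\label{average}
\frac1N\sum_{i=0}^{N-1}D(T^i(x,y))\le2\eps\qquad\text{if }x\in B(x_0,2\tau),\ 0<d(x,y)\le r.
\end{equation}
If not, take pairs $(x_j,y_j)$ that violate the inequality, with $d(x_j,y_j)\to0$. We may assume that $\gamma_{x_jy_j}$ converges to a line $\gamma$ contained in $X$. Consider the polygons with vertices $f(\gamma_{x_jy_j}(i\,d(x_j,y_j)))$, $0\le i\le N(x_j,y_j)$. By \eqref{orbit} their length is at most $(1-2\eps)\tau$. They converge uniformly to $f\circ\gamma|_{[0,\tau]}$, whose length is at least $(1-\eps)\tau$ by \eqref{speed}. This contradicts the lower semicontinuity of length.

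Let $A$ be the set of pairs in $X^{(2)}$ with $x\in B(x_0,\tau)$ and $d(x,y)\le r$. Define $A'$ in the same way, with $2\tau$ in place of $\tau$. The function $N$ is $T$-invariant, and $T^{-i}(A\cap\{N=l\})\subset A'\cap\{N=l\}$ for $0\le i<l$. By Lemma \ref{l:pres},
\[
\int_{A\cap\{N=l\}}D\,d(\mu\otimes\mu)\le\int_{A'\cap\{N=l\}}D\circ T^i\,d(\mu\otimes\mu).
\]
Average over $i$, use \eqref{average}, and sum over $l$. We get
\begin{equation}\label{upper}
\int_AD\,d(\mu\otimes\mu)\le2\eps\,(4\tau)^\alpha(2r)^\alpha .
\end{equation}

\smallskip
$(iii)$ \emph{This is impossible if $\alpha>k$.}
Let $a\in X$ and $B=X\cap B(a,r/2)$, so that $\mu(B)=r^\alpha$. For $0<\eta<1$, split $f(B)$ into at most $C_k\eta^{-k}$ Borel sets of diameter at most $\eta r$. By the Cauchy--Schwarz inequality, the pairs of $B\times B$ with $|f(x)-f(y)|\le\eta r$ have measure at least $C_k^{-1}\eta^kr^{2\alpha}$. The pairs with $d(x,y)\le2\eta r$ have measure at most $(4\eta)^\alpha r^{2\alpha}$. On the first set minus the second, $D\ge1/2$. If $\alpha>k$, a small $\eta$ therefore gives
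\[
\int_{B\times B}D\,d(\mu\otimes\mu)\ge c\,r^{2\alpha},\qquad c=c(\alpha,k)>0.
\]
Integrate this over $a\in B(x_0,\tau/2)$ with respect to $\mu$. Every pair of distinct points that occurs lies in $A$, and it occurs for a set of centres $a$ of measure at most $r^\alpha$. Hence $\int_AD\,d(\mu\otimes\mu)\ge c\,\tau^\alpha r^\alpha$. For small $\eps$ this contradicts \eqref{upper}.
\end{proof}

\section{Proof of Theorem \ref{t:rigid}: the support is flat}\label{s:flat}

We now know that $\alpha=k\ge1$. Let $X_0\neq\emptyset$ be the union of the $k$-dimensional analytic submanifolds of $Z$ contained in $X$. Let $c_k$ be the constant such that $\HH^k$ is $c_k$ times Lebesgue measure on $\R^k$.

\subsection{The regular part}

\begin{lemma}\label{l:regular}
The set $X_0$ is open in $X$ and is a horizontal analytic submanifold of $Z$. In particular $k\le m$. If $g$ is the induced Riemannian metric, then $\mu=c_k\mathrm{vol}_g$ on $X_0$.
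\end{lemma}

\begin{proof}
Let $L\subset X$ be an analytic $k$-submanifold, and suppose that it is not horizontal. After shrinking $L$, there is a smooth $1$-form $\omega$ that annihilates the $Y_i$ and is bounded away from zero on $TL$. Integrating along horizontal curves from $p\in L$, we see that for small $r$ the points $p'\in B(p,r)$ satisfy
\[
|p'-p|\le Cr,\qquad|\omega_p(p'-p)|\le Cr^2 .
\]
So $L\cap B(p,r)$ has Euclidean $k$-volume $O(r^{k+1})$, uniformly in $p$. This gives $\HH^{k+1}(L)>0$, contrary to \eqref{muH}.

Thus $L$ is horizontal, and $\pi$ is an isometric immersion of $(L,g)$ in $\R^m$. The images of its geodesics have locally bounded curvature. Hence, for $p,p'$ near a given point of $L$,
\begin{equation}\label{chord}
|\pi p-\pi p'|\le d(p,p')\le d_g(p,p')\le\bigl(1+C|\pi p-\pi p'|^2\bigr)\,|\pi p-\pi p'| .
\end{equation}
Together with \eqref{muH}, this shows that $\mu=c_k\mathrm{vol}_g$ on $L$.

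It remains to see that $L$ is open in $X$. Let $L_0$ be a compact neighbourhood in $L$ of a point $x_0$, and suppose that points $p\in X\setminus L_0$ tend to $x_0$. Let $x\in L_0$ be nearest to $p$, and put $\delta=d(p,x)$. Then $x\to x_0$. The open ball of centre $p$ and radius $\delta$ lies in $B(x,2\delta)\setminus L_0$. Therefore
\[
(4\delta)^k=\mu(B(x,2\delta))\ge(1-o(1))(4\delta)^k+(2\delta)^k,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{l:geod}
For every unit vector $v\in T_xX_0$ there is a unique line $\gamma_v$ contained in $X$ with $\gamma_v(0)=x$ and $\dot\gamma_v(0)=v$. It agrees with the $g$-geodesic of velocity $v$ wherever the latter is defined.
\end{lemma}

\begin{proof}
Take $p_j=\exp_x(s_jv)$ with $s_j\downarrow0$, and put $r_j=d(x,p_j)$. We may assume that $\gamma_j=\gamma_{xp_j}$ converges to a line $\gamma$ contained in $X$. Set $w_j(t)=(\pi\gamma_j(t)-\pi x)/t$. By \eqref{chord}, $w_j(r_j)\to d\pi(v)$.

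Let $t=2^ir_j\le t_0$, where $i\ge0$ and $t_0$ is small and fixed. By \eqref{orbit} the point $\gamma_j(2t)$ is in $X$, hence in the neighbourhood of $x$ where \eqref{chord} holds. The vectors $a=\pi\gamma_j(t)-\pi x$ and $b=\pi\gamma_j(2t)-\pi\gamma_j(t)$ satisfy $|a|,|b|\le t$ and $|a+b|\ge2t(1-Ct^2)$. The parallelogram identity gives $|a-b|\le Ct^2$, that is, $|w_j(2t)-w_j(t)|\le Ct$. Summing a geometric series, we find
\[
|w_j(t)-w_j(r_j)|\le Ct
\]
at all these times, with $C$ independent of $j$. Passing to the limit, every interval $[t/2,t]$ with $t\le t_0$ contains a time $t'$ such that $|(\pi\gamma(t')-\pi x)/t'-d\pi(v)|\le Ct$. Since $\gamma$ is differentiable and horizontal, $\dot\gamma(0)=v$.

As $d\le d_g$, a line contained in $X$ is a minimizing $g$-geodesic for as long as it stays in the open set $X_0$. By continuity it cannot leave $X_0$ while that geodesic is defined. Uniqueness follows from analyticity.
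\end{proof}

In particular $d(x,\exp_xw)=|w|$ whenever $\exp_xw$ is defined. So the small balls of $X$ centred at $x\in X_0$ are Riemannian balls, and by \eqref{U} they have Euclidean volume. Near $x$, the reflection $\sigma_x$ is the geodesic symmetry, and it preserves volume by Lemma \ref{l:pres}. Thus Lemma \ref{l:riem}(i) applies to $X_0$.

\subsection{The exponential map}

The manifold $X_0$ is not yet known to be complete. However, its exponential maps extend to
\[
\Exp_x:T_xX_0\to X,\qquad\Exp_x(tv)=\gamma_v(t)\quad(|v|=1,\ t\ge0).
\]
This map is injective by Lemma \ref{l:line}. It is also continuous: if $v_j\to v$, every limit of the $\gamma_{v_j}$ is a line that agrees with $\gamma_v$ near $0$. We show that it is analytic along most rays.

\begin{lemma}\label{l:exp}
Let $O$ be a connected, relatively compact, analytic submanifold of the unit tangent bundle of $X_0$. There is an analytic function $\psi\not\equiv0$ on $O$ such that $(v,t)\mapsto\gamma_v(t)$ is analytic on $\{\psi\ne0\}\times\R$.
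\end{lemma}

\begin{proof}
Let $u(v,t)$ be the control of $\gamma_v$, and let $c(v,t)$ be its lift to $G$ with $c(v,0)=e$. By Lemma \ref{l:geod}, both are analytic on $O\times(-\delta,\delta)$ for some $\delta>0$. Let $W(v)$ be the span of the vectors $u(v,t)$, $|t|<\delta$. Consider the linear system
\begin{equation}\label{system}
\lambda\bigl(\Ad_{c(v,t)}u(v,t')\bigr)=\langle u(v,t),u(v,t')\rangle,\qquad|t|,|t'|<\delta,
\end{equation}
in the unknown $\lambda\in\mathfrak g^*$. By tameness it is solvable for every $v$. Any solution $\lambda$ gives \eqref{normal} on $(-\delta,\delta)$ with $W=W(v)$. By analyticity in $t$, we then have
\[
\gamma_v(t)=\Gamma\bigl((\gamma_v(0),W(v),\lambda),t\bigr)\qquad\text{for all }t\in\R .
\]
So it suffices to make $W(v)$ and $\lambda$ depend analytically on $v$.

Let $l$ be the maximum of $\dim W(v)$. Choose times $t_1,\dots,t_l$ such that the Gram determinant $\psi_1(v)$ of the vectors $u(v,t_i)$ is not identically zero. Then $W(v)$ is analytic on $\{\psi_1\neq0\}$.

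Let $l'$ be the maximal rank of \eqref{system}. Choose $l'$ equations and $l'$ unknowns whose minor $\psi_2(v)$ is not identically zero. Where $\psi_2\ne0$, these equations imply all the others, because the system is solvable. Setting the other unknowns equal to zero and using Cramer's rule, we get an analytic solution $\lambda(v)$. Take $\psi=\psi_1\psi_2$.
\end{proof}

\subsection{Vanishing of the curvature}

\begin{proposition}\label{p:flat}
The Riemannian manifold $X_0$ is flat.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:exp} to a small open subset $O$ of the unit tangent bundle, and put $O'=\{\psi\ne0\}$. This set is open and dense in $O$. By Lemma \ref{l:riem}(ii), it is enough to prove that $\Ric(v,v)\le0$ for $v\in O'$.

For $v\in O'$ based at $x$, and $t>0$, let $J(v,t)\ge0$ be the $k$-dimensional Jacobian of $\pi\circ\Exp_x$ at $tv$. The function $J^2$ is analytic, and $J(v,t)=\theta(v,t)$ for small $t$. If $J(v,t)>0$, then $\Exp_x$ is an immersion at $tv$ with values in $X$. In this case $\gamma_v(t)\in X_0$, and $\Exp_x$ is a local diffeomorphism into $X_0$ with Jacobian $J$. By Lemma \ref{l:riem}(i) and analyticity in $t$,
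\begin{equation}\label{shift}
J(v_s,t)=J(v,t)\qquad\text{for all small $s$ and all }t>0.
\end{equation}

We claim that $J(v,\cdot)$ never vanishes. Otherwise let $t_0$ be its first zero. The zeros are isolated, so $J(v,t_0+s)>0$ for small $s>0$. Put $w=v_s$. Then $p=\gamma_w(t_0)=\gamma_v(t_0+s)$ belongs to $X_0$. At the same time, by \eqref{shift}, $t_0$ is the first zero of $J(w,\cdot)$.

Put $y=\gamma_w(0)$ and $\rho=d(y,\cdot)$. For $0<t<t_0$ we have $\rho=|\Exp_y^{-1}|$ near $\gamma_w(t)$. So $\rho$ is smooth there, its gradient is the radial field, and its Laplacian at $\gamma_w(t)$ is
\[
\Delta_g\rho=\partial_t\log\bigl(t^{k-1}J(w,t)\bigr).
\]
Take $z=\gamma_w(t_0+\eta)$, with $\eta>0$ so small that $d(z,\cdot)$ is smooth near $p$ in $X_0$. By the triangle inequality, $\rho+d(z,\cdot)$ attains its minimum at each $\gamma_w(t)$, $0<t<t_0$. Hence
\[
\Delta_g\rho\ge-\Delta_gd(z,\cdot)\ge-C\qquad\text{at $\gamma_w(t)$, as }t\uparrow t_0 .
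\]
Thus $\log J(w,t)$ stays bounded below as $t\uparrow t_0$. This contradiction proves the claim.

It follows that $\gamma_v|_{[0,\infty)}$ is a minimizing geodesic of $X_0$. Along it, $\Ric(\dot\gamma_v,\dot\gamma_v)$ is constant by Lemma \ref{l:riem}(i). By the second variation formula, as in Myers' theorem, this constant cannot be positive.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:rigid}]
Fix $x\in X_0$, identify $T_xX_0$ with $\R^k$, and write $\Phi=\Exp_x$. We first show that
\begin{equation}\label{lipvol}
\Phi\text{ is $1$-Lipschitz},\qquad\mu(\Phi(A))=\HH^k(A)\quad\text{for compact }A\subset\R^k .
\end{equation}
If $k=1$, then $\Phi$ is a line and this is clear. Let $k\ge2$. Apply Lemma \ref{l:exp} to the unit sphere of $T_xX_0$, and let $\Omega\subset\R^k\setminus\{0\}$ be the cone over $\{\psi\neq0\}$. It is open, and its complement is a null set.

By Proposition \ref{p:flat}, $\pi\circ\Phi$ is an isometric immersion near the origin. By analytic continuation along rays, it is one on all of $\Omega$. Hence $\Phi$ is an injective local isometry from $\Omega$ into $X_0$. A Euclidean segment $[a,b]$ with $a\in\Omega$ and $0\notin[a,b]$ has only finitely many points outside $\Omega$, because $\psi$ is analytic. Since $\Phi$ is continuous, $d(\Phi(a),\Phi(b))\le|a-b|$. Such pairs $(a,b)$ are dense, so $\Phi$ is $1$-Lipschitz. It therefore maps $\R^k\setminus\Omega$ to a $\mu$-null set, and \eqref{lipvol} follows from Lemma \ref{l:regular}.

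Now let $B$ be the closed Euclidean ball of centre $a$ and radius $r$. By \eqref{lipvol} and \eqref{U}, $\Phi(B)$ is a compact subset of full measure in $X\cap B(\Phi(a),r)$. As $X$ is the support of $\mu$, the set $\Phi(B)$ contains every point of $X$ at distance less than $r$ from $\Phi(a)$. So $\Phi$ is onto. Since $\Phi$ is injective, $d(\Phi(a),\Phi(b))<r$ implies $|a-b|\le r$. Thus $\Phi$ is an isometry from $\R^k$ onto $X$.
\end{proof}

\section{Proof of Theorems \ref{t:three} and \ref{t:tame} and of Corollary \ref{c:dim}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:tame}]
Rectifiable sets have unit density by \cite[Theorem 9]{Ki}. Conversely, assume that $E$ has unit density. Almost every $q\in E$ is tame and satisfies the conclusion of Proposition \ref{p:blow}. Since $\HH^\alpha(E)>0$, such points exist, and Theorem \ref{t:rigid} shows that $\alpha$ is an integer $k\le m$.

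Fix such a point $q$, with its compact set $K$, and put $E_r=K\cap B(q,r)$. Condition (i) of Theorem \ref{t:bate} holds. Given $r_j\to0$, pass to a subsequence along which $K_j$ converges to $X$. By Theorem \ref{t:rigid}, $X$ is isometric to $\R^k$, so $X\cap B(0,1)$ is the closure of the corresponding open ball. Hence the sets $\delta_{1/r_j}E_{r_j}$ converge to $X\cap B(0,1)$ in the Hausdorff distance. The rescaled distances converge uniformly, so $(E_{r_j},d_M/r_j)$ converges to the unit ball of $\R^k$ in the Gromov--Hausdorff sense. As the sequence $r_j$ was arbitrary, condition (ii) holds as well. Theorem \ref{t:bate}, applied in the metric completion of $M$, shows that $E$ is $k$-rectifiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:three}]
Every group $G_q$ has step at most three, so every point is tame by Proposition \ref{p:tame}. Apply Theorem \ref{t:tame}.
\end{proof}

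\begin{proof}[Proof of Corollary \ref{c:dim}]
Let $E$ be measurable with finite measure, and let $E'$ be the set of its points at which the density is one. By Theorem \ref{t:federer} applied to $E\setminus E'$, the set $E'$ has unit density. If $\HH^\alpha(E')>0$, Proposition \ref{p:blow} and Theorem \ref{t:rigid} show that $\alpha$ is an integer not larger than $m$.
\end{proof}

\end{document}
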